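\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{question}{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\susp}{\operatorname{Susp}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title[The Hauptvermutung for complex hypersurfaces]
{Topological Equisingularity, Singular Strata and the Hauptvermutung for Complex Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hauptvermutung fails for germs of complex hypersurfaces, and that it fails inside a
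topologically trivial family. We give an algebraic family of normal hypersurface germs that is
trivialized by ambient homeomorphisms, but whose special member is not subanalytically homeomorphic to
the others. We also show that one embedded topological type can contain infinitely many subanalytic types.

The same construction shows that the locus where a complex hypersurface has a given topological type
need not be smooth. It can be an ordinary cusp, or any weighted homogeneous isolated hypersurface
singularity whose link is a sphere. The examples are obtained by substituting such a singularity for one
variable of a cubic with vanishing Hessian.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction and statement of results.}

In 1971 Zariski \cite{zariski} raised a series of questions on what the embedded topological type of a
complex hypersurface singularity determines. This paper answers two questions of this kind.

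\begin{question}\label{q1}
Are topologically equivalent germs of complex hypersurfaces subanalytically homeomorphic?
Is this true at least for the members of a topologically trivial family?
\end{question}

\begin{question}\label{q2}
Is the set of points at which a complex hypersurface has a given embedded topological type nonsingular?
\end{question}

By Shiota and Yokoi \cite{SY}, compact polyhedra are subanalytically homeomorphic if and only if they
are PL homeomorphic. Thus Question \ref{q1} is the Hauptvermutung for complex hypersurface germs.
For general polyhedra the Hauptvermutung was disproved by Milnor \cite{milnor61}, and related phenomena
for real polynomial germs were found by King \cite{king76,king78}. Isolated complex hypersurface
singularities behave better. By L\^e and Ramanujam \cite{LR}, the members of a topologically trivial
family of isolated singularities in $\C^n$, $n\ne3$, have diffeomorphic embedded links, so they are PL equivalent.

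Question \ref{q2} asks whether the partition of a hypersurface by topological type is a stratification
by complex manifolds. For the type of a smooth point the answer is yes, by A'Campo \cite{acampo} and
L\^e \cite{le}. Fern\'andez de Bobadilla \cite{bob06} conjectured a positive answer when the set in
question is a curve and is the whole singular locus, and related this to L\^e's conjecture on injective
germs $(\C^2,0)\to(\C^3,0)$. In \cite{bob13} he found topologically trivial families in which a singular
critical curve deforms to a smooth one.

As far as we know, neither question has been answered for hypersurfaces with arbitrary singularities.

\subsection{Statement of main results}
Both parts of Question \ref{q1} have a negative answer.

\begin{thm*}[Theorem \ref{family}]
There is an algebraic family of normal hypersurface germs $(V_s,0)\subset(\C^{40},0)$, $s\in\C$, that is
topologically trivial, and such that $(V_0,0)$ is not subanalytically homeomorphic to $(V_s,0)$ for any $s\neq0$.
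\end{thm*}

\begin{thm*}[Theorem \ref{infinite}]
There are infinitely many normal algebraic hypersurface germs in $(\C^{42},0)$ that have the same
embedded topological type and are pairwise not subanalytically homeomorphic.
\end{thm*}

In these theorems the topological equivalences are ambient. The subanalytic ones are excluded even
between the abstract germs.

The answer to Question \ref{q2} is also negative. For a polynomial $h(z_1,\dots,z_m)$ put
\begin{equation}\label{explicit}
F=w_1\bigl(a_1y_1+a_2y_2+a_3y_3\bigr)+w_2\bigl(a_4y_1+(h(z)-a_1)y_2+a_5y_3\bigr).
\end{equation}

\begin{thm*}[Theorem \ref{singularstratum}]
Let $h$ be weighted homogeneous with an isolated critical point, and suppose that its link is homeomorphic
to a sphere. The set of points at which $V(F)\subset\C^{m+10}$ has the same topological type as at the origin is
\[
S=\{a=0,\ w=0,\ y=0,\ h(z)=0\},
\]
and $V(F)$ is topologically trivial along $S$.
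\end{thm*}

For $h=z_1^2+z_2^3$ this is a hypersurface of $\C^{12}$ whose smallest topological stratum is a cusp.

\subsection{The construction and its sources}
We start from a cubic $P$ and a linear function $t$ that is not a limit of multiples of $dP$. Such a $t$ exists
because the Hessian of $P$ vanishes identically; the cubics we use are of the kind studied by
Perazzo \cite{perazzo}. We then replace $t$ by $h(z)$. On links, this is the knot product of Kauffman and
Neumann \cite{KN}, applied to a stratified sphere.

The substitution does not change the homotopy type of any stratum. On most strata this holds because $t$ is a
trivial fibration. The remaining strata have finite fundamental groups, and there it follows from a condition on the
monodromy of $h$. A homeomorphism is then produced by the stratified $s$-cobordism theorem of Browder and
Quinn \cite{BQ}, together with the classical device of multiplying by a circle to remove Whitehead torsion.
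Subanalytic homeomorphisms are excluded by Reidemeister torsion, as in Milnor's example \cite{milnor61}.
The use of $h$-cobordisms in equisingularity goes back to \cite{LR}; see \cite{bob13} for non-isolated singularities.

\subsection{What is not decided}
Our hypersurfaces have multiplicity $3$ at all points of $S$. Hence they do not answer Zariski's multiplicity
question for families. Their singular loci are much larger than $S$, so they do not contradict the conjecture
of \cite{bob06}. We do not know the smallest dimensions in which such examples exist.

\subsection*{Notation and terminology.}
We write $V(f)$ for the zero set of $f$. A family of germs $(V_s,0)\subset(\C^n,0)$ is \emph{topologically trivial}
if there is a germ of homeomorphism $(x,s)\mapsto(\Phi_s(x),s)$ with $\Phi_0=\mathrm{id}$, $\Phi_s(0)=0$ and
$\Phi_s(V_0)=V_s$. A homeomorphism is \emph{stratified} if it maps each stratum onto the corresponding one.
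We denote the join by $*$, the suspension by $\susp$, and the Euler characteristic with compact supports by
$\chi_c$. For the basic properties of Whitney stratifications we refer to \cite{GWPL,mather}.


\part{Topologically trivial hypersurfaces.}

\section{Two cubics and their stratifications}\label{cubics}

Let $U\times U'\to Z$, $(w,y)\mapsto wy$, be a bilinear map of complex vector spaces such that $wy\ne0$ whenever
$w\neq0$ and $y\ne0$. Let $t\in Z$ be an element that is not of the form $wy$. We use two such data.
\begin{enumerate}
\item[(I)] $U=\C^2$, $U'=\C^3$, $Z=U\otimes U'$, and $t=e_1\otimes e_1+e_2\otimes e_2$.
\item[(II)] $U$, $U'$, $Z$ are the spaces of forms of degrees $1$, $4$, $5$ in $v=(v_1,v_2,v_3)$, the map is
multiplication, and $t=v_1^5+v_2^5+v_3^5$.
\end{enumerate}
Put $k=\dim U$ and
\[
W=Z^*\times U\times U',\qquad P(A,w,y)=A(wy),\qquad t(A,w,y)=A(t).
\]
Thus $\dim W=11$ in case (I), and $\dim W=21+3+15=39$ in case (II).

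\subsection{The rank strata}\label{rank}
The \emph{rank} of $A\in Z^*$ is the rank of the bilinear form $(w,y)\mapsto A(wy)$. Let $R_r$ and $R_{\le r}$ be the sets
of $A$ of rank $r$ and of rank at most $r$. Consider
\[
\widetilde R=\{(A,[w])\in Z^*\times\proj(U);\ A(wU')=0\}.
\]
This is a vector bundle over $\proj(U)$, of rank $3$ in case (I) and $6$ in case (II). The projection
$\widetilde R\to R_{\le k-1}$ is proper and surjective. It is a homeomorphism over $R_{k-1}$ and has fibers $\proj^1$ over $R_{k-2}$.

In case (II), an element of rank $1$ annihilates all quintics that vanish at some point of $\proj^2$. Hence it is the
evaluation $\ev_v$ at some $v\ne0$, and
\[
R_1=(\C^3\setminus0)/\mu_5 ,
\]
where $\mu_5$ is the group of fifth roots of unity.

It follows that $R_{\le k-1}$ has codimension $2$, resp.\ $13$, in $Z^*$. The preimage of $R_{\le k-2}$ has
codimension $3$, resp.\ $4$, in $\widetilde R$. Therefore $R_k$ and $R_{k-1}$ are simply connected.

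\subsection{The stratification of $W$}
For $(w,y)\ne(0,0)$ define a subspace of $Z$ by
\[
Z_{w,y}=\begin{cases}\C\,wy& \text{if } w\ne0,\ y\ne0,\\ Uy&\text{if } w=0,\ y\neq0,\\ wU'&\text{if } w\neq0,\ y=0.\end{cases}
\]
Its dimension is constant in each of the three cases, and it never contains $t$.

\begin{defi}
Each of these three cases gives two subsets of $W$, according as $A$ vanishes on $Z_{w,y}$ or not. We call these six sets the
\emph{outer strata}. The other strata of $W$ are the sets $R_r=R_r\times\{0\}\times\{0\}$, $0\le r\le k$.
\end{defi}

All strata are connected cones, and $V(P)$ is the complement of the open one.

\begin{lem}\label{whitney}
This is a Whitney stratification of $W$, and $t$ is a submersion on every stratum other than $R_0=\{0\}$.
On each outer stratum, $t$ is a trivial fibration over $\C$.
\end{lem}

\begin{proof}
Whitney's conditions hold at a general point of each stratum. Hence they hold along any stratum that is an orbit of
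a linear group preserving all strata.

Where $w\ne0$ and $y\neq0$, the function $P$ is a submersion and there is nothing to prove. Near a point with $w=0$ and
$y\ne0$, consider the map
\begin{equation}\label{model}
(A,w,y)\longmapsto(w,\eta)\in U\times U^*,\qquad \eta=A(\,\cdot\,y).
\end{equation}
It is a submersion because multiplication by $y$ is injective. Our strata are the preimages of
\[
\{\eta(w)\ne0\},\quad\{w\ne0,\ \eta(w)=0\},\quad\{w=0,\ \eta\ne0\},\quad\{0\}.
\]
These sets form a Whitney stratification, since the last two are orbits of $GL(U)$. The points with $w\ne0$ and $y=0$ are
treated in the same way.

If $Z=U\otimes U'$, with $U$ and $U'$ of any dimensions, each $R_r$ is an orbit of $GL(U)\times GL(U')$. This proves
Whitney's conditions for such data, and in particular in case (I).

In case (II), $R_0$ and $R_1$ are orbits of $GL_3$. The stratification is the pullback of the one for $U\otimes U'$ under the map induced by
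$Z^*\to(U\otimes U')^*$. So it remains to see that this map is transverse to the set of forms of rank $k-1$.
Let $A\in R_{k-1}$ and let $w$ span its kernel in $U$. The conormal space at $A$ to that set is
$\{w\otimes y;\ A(Uy)=0\}$. It injects into $Z$, which is the required transversality.

In both cases we see that the conormal vectors to $R_{k-1}$ in $Z^*$ are products $wy$. Hence $t$ is a submersion on $R_{k-1}$.
It is a submersion on $R_k$, which is open in $Z^*$. In case (II) it is a submersion on $R_1$, because $t(\ev_v)=v_1^5+v_2^5+v_3^5$.

Finally, let $M$ be an outer stratum. Using a Hermitian metric, choose $A_{w,y}\in Z^*$, depending smoothly on
$(w,y)$, that vanishes on $Z_{w,y}$ and satisfies $A_{w,y}(t)=1$. The translations $A\mapsto A+cA_{w,y}$, $c\in\C$,
preserve $M$ and trivialize $t|_M$.
\end{proof}


\section{Substitution of a weighted homogeneous polynomial}\label{substitution}

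Let $h:\C^m\to\C$, $m\ge2$, be weighted homogeneous of degree $d$ with positive integer weights, and
suppose that $dh\ne0$ outside the origin. We recall the following facts from \cite{milnor68}. Over $\C^*$, $h$ is a locally trivial fibration.
Its fiber $G=h^{-1}(1)$ has the homotopy type of a bouquet of $(m-1)$-spheres. Let $T$ be the monodromy on
$H^{m-1}(G;\Z)$ and let $\Delta$ be its characteristic polynomial. For $m\ne3$, the link of $V(h)$ is homeomorphic to
$S^{2m-3}$ if and only if $\Delta(1)=\pm1$. For $m=3$, the link of a singular point is never a sphere.

We assume from now on that
\begin{equation}\label{H}
m\ne3,\qquad\Delta(1)=\pm1,\qquad\text{and, in case (II), }\ 5\nmid d .
\end{equation}
Then $T-1$ is invertible over $\Z$. In case (II) so is $T^5-1$. Indeed, the eigenvalues of $T$ are $d$th roots of unity, and
on these the fifth power is a Galois automorphism. Hence $T^5$ and $T$ have the same characteristic polynomial.

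Define
\[
X=\{(z,\xi)\in\C^m\times W;\ h(z)=t(\xi)\},\qquad \pi(z,\xi)=\xi,
\]
and put
\[
F=P\circ\pi,\qquad V^h=V(F),\qquad S=\pi^{-1}(0)\cong V(h).
\]
Since $t$ is linear, we may identify $X$ with the vector space $\C^m\times\ker t$. In case (I), $F$ is the polynomial \eqref{explicit}.

The map $\pi$ is open, because $h$ is. It is a submersion where $z\ne0$. By Lemma \ref{whitney} it is transverse to all
strata outside the origin of $X$. Hence $S\setminus0$ and the sets
\[
M^h=\pi^{-1}(M),\qquad M\ne\{0\}\text{ a stratum of }W,
\]
form a Whitney stratification of $X\setminus0$. It is invariant under the action of $\C^*$ on $X$ that has the given weights on $z$ and
weight $d$ on $\xi$.

\begin{prop}\label{equivalence}
For every stratum $M\ne\{0\}$, the map $\pi:M^h\to M$ is a homotopy equivalence.
\end{prop}

\begin{proof}
If $M$ is outer, then $M\cong M_0\times\C$ with $t$ the second projection. So $M^h\cong M_0\times\C^m$ and the claim is clear.

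Let $M=R_r$, and let $\widetilde M$ be its universal covering. By Subsection \ref{rank}, either $\widetilde M=M$, or
$\widetilde M=\C^3\setminus0$ and $M=\widetilde M/\mu_5$. The group $\C^*$ acts on $\widetilde M$ by scalars, and $t$ lifts to a
submersion, homogeneous of degree $\nu=1$, resp.\ $\nu=5$. Put
\[
\widetilde M^h=\{(z,x)\in\C^m\times\widetilde M;\ h(z)=t(x)\}.
\]
These spaces have finite homotopy type. By Whitehead's theorem it suffices to show that $\widetilde M^h$ is simply connected and that
$\pi:\widetilde M^h\to\widetilde M$ induces an isomorphism on integral cohomology.

The smooth hypersurface $D=\{t=0\}\subset\widetilde M$ is not empty. Otherwise $t$ would map the null-homotopic circle
orbits to loops of degree $\nu$ in $\C^*$. Over $\widetilde M\setminus D$, the map $\pi$ is a fibration with connected fiber $G$.
Each point of $D$ has a basis of neighborhoods $O=\{|t|<\varepsilon\}\times(\text{ball})$, and
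\begin{equation}\label{contractible}
\pi^{-1}(O)=\{|h|<\varepsilon\}\times(\text{ball})\quad\text{is contractible.}
\end{equation}

The complement of $\pi^{-1}(D)$ in the complex manifold $\widetilde M^h$ is connected and dense, and its fundamental group surjects onto that of
$\widetilde M^h$. This group is normally generated by the loops in one fiber and by lifts of meridians of $D$, since $\widetilde M$ is simply
connected. All these loops can be taken in sets of the form \eqref{contractible}. Hence $\widetilde M^h$ is simply connected.

By \eqref{contractible} we also have $\pi_*\Z=\Z$, and the only higher direct image that may be non-zero is
\[
\mathcal F=R^{m-1}\pi_*\Z=j_!\,t^*\mathcal H .
\]
Here $j$ is the inclusion of $\widetilde M\setminus D$, and $\mathcal H$ is the local system on $\C^*$ with monodromy $T$.
Parallel transport lifts the flow $x\mapsto e^{i\theta}x$, $\theta\in\R$, to $\mathcal F$. By homotopy invariance, this lift acts trivially on
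$H^*(\widetilde M;\mathcal F)$. At time $2\pi$ it is the identity on $\widetilde M$ and acts by $T^\nu$ on $\mathcal F$. Thus $T^\nu-1$ is an automorphism of
$\mathcal F$ that induces zero on cohomology, so $H^*(\widetilde M;\mathcal F)=0$. The Leray spectral sequence completes the proof.
\end{proof}


\section{Topological triviality along $S$}

\begin{thm}\label{trivial}
Under the assumption \eqref{H} there is a homeomorphism
\[
H:X\longrightarrow\R^{2m-2}\times W,\qquad H(0)=0,
\]
that maps $\pi^{-1}(M)$ onto $\R^{2m-2}\times M$ for every stratum $M$ of $W$. In particular,
\[
H(V^h)=\R^{2m-2}\times V(P),\qquad H(S)=\R^{2m-2}\times\{0\}.
\]
\end{thm}

\begin{rem}[Strategy of proof]
We follow the proof of the generalized Poincar\'e conjecture. Removing two balls from the link of $X$ leaves a stratified
$h$-cobordism. It need not be a product, but it becomes one after multiplication by $\R$. The radial direction of $X$ supplies this factor.
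\end{rem}

\begin{proof}
Let $\Lambda\subset X$ be a weighted unit sphere. It is transverse to the orbits of $\R_{>0}$, hence to the strata, and
$X\setminus0\cong\Lambda\times\R$ as stratified sets. The smallest stratum $K=S\cap\Lambda$ of $\Lambda$ is a homotopy sphere of dimension $2m-3$.

\medskip\noindent\emph{Step 1.}
The map $\pi|_\Lambda$ is a submersion along $K$. Choose two points of $K$. Near each of them take smooth coordinates on $\Lambda$,
with values in $\R^{2m-3}\times W$, in which $\pi$ is the projection. Let $B_0$ and $B_1$ be small disjoint closed round balls in these
coordinates, centered at the two points. Let $C$ be the complement in $\Lambda$ of their interiors. The strata of $W$ are cones, so the
stratification of $C$ is a product near its boundary $\partial B_0\sqcup\partial B_1$.

Let $N=M^h\cap\Lambda$. The map $\pi:N\to M$ is a homotopy equivalence by Proposition \ref{equivalence}. So is
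$\pi:N\cap B_i\to M$, by the choice of coordinates. Hence the inclusion $N\cap B_i\to N$ is a homotopy equivalence. Since
$N\cap B_i\cong(N\cap\partial B_i)\times(0,1]$, the inclusions
\[
N\cap\partial B_i\longrightarrow N\cap C,\qquad i=0,1,
\]
are homotopy equivalences too. Moreover $\dim_\C M\ge3$, so $\dim N\ge7$.

The remaining stratum $K\cap C$ is an $h$-cobordism of dimension at least $5$ if $m\ge4$. If $m=2$, it consists of two arcs
from $\partial B_0$ to $\partial B_1$.

\medskip\noindent\emph{Step 2.}
By Proposition \ref{cobordism} there is a stratified homeomorphism
\[
\partial B_0\times[0,1]\times\R\longrightarrow C\times\R
\]
that is the identity on $\partial B_0\times\{0\}\times\R$ and commutes with integer translations. Extend it by the identity on
$B_0\times\R$ and add the two ends. We obtain a stratified homeomorphism of pairs
\begin{equation}\label{half}
\bigl(\susp(B_0\cup C),\ \susp\partial B_1\bigr)\cong\bigl(\susp B_0,\ \susp\partial B_0\bigr).
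\end{equation}
Here and below, suspension points and cone points are assigned to the smallest stratum.

\medskip\noindent\emph{Step 3.}
Let $\Lambda_W$ be the unit sphere of $W$, with the induced stratification. Then $B_i\cong D^{2m-3}*\Lambda_W$, and therefore
\[
(\susp B_i,\ \susp\partial B_i)\cong(D^{2m-2}*\Lambda_W,\ S^{2m-3}*\Lambda_W).
\]
The right-hand side is the cone over $S^{2m-3}*\Lambda_W$, together with its base. By \eqref{half}, the space
\[
X\cup\{\infty\}=\susp\Lambda=\susp(B_0\cup C)\cup\susp B_1
\]
is a union of two such cones, glued by a stratified homeomorphism of their bases. Coning off the gluing map gives a stratified homeomorphism
\[
X\cup\{\infty\}\cong S^{2m-2}*\Lambda_W
\]
that sends $S\cup\{\infty\}$ onto $S^{2m-2}$.

The target is the unit sphere of $\R^{2m-1}\times W$. Stereographic projection from the image of $\infty$ multiplies the
$W$-component by a positive number, so it preserves the strata. Composing with it, and then with a translation of $\R^{2m-2}$, we obtain $H$.
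\end{proof}


\part{Applications.}

\section{Singular topological strata}

In case (II) we put
\[
Y=\pi^{-1}(R_{\le1})=\{(z,v);\ h(z)=v_1^5+v_2^5+v_3^5\}/\mu_5 .
\]
We first show that $S$ and $Y$ are determined by the topology of $V^h$.

\begin{prop}\label{recognition}
The hypersurface $V^h$ is normal. Let $h$ and $h'$ satisfy \eqref{H} with the same $m$. Then every homeomorphism between
open subsets of $V^h$ and $V^{h'}$ preserves the sets $S$ and, in case (II), the sets $Y$.
\end{prop}

\begin{proof}
For a space $E$, let $\sigma(E)$ be the closed set of points that have no neighborhood homeomorphic to a Euclidean space.
We use the following observation three times. Let $E_1\subset E_0$ be non-empty closed unions of strata of $W$. Suppose that
$E_0\setminus E_1$ is a complex submanifold, and that $E_0\times\C^{m-1}$ is not a topological manifold at any point lying over
a dense subset of $E_1$. Then
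\begin{equation}\label{sigma}
\sigma(\pi^{-1}E_0)=\pi^{-1}E_1 .
\end{equation}
Indeed, $\pi^{-1}(E_0\setminus E_1)$ is a manifold by transversality. The opposite inclusion holds because $\pi$ is open and is a submersion on
a dense subset of each of its fibers.

The critical locus of $P$ is given by $wy=0$, $A(Uy)=0$ and $A(wU')=0$. It equals $\Sigma'\cup\Sigma''$, where $\Sigma'$ and
$\Sigma''$ are the closures of the outer strata
\[
\{w=0,\ y\ne0,\ A(Uy)=0\}\quad\text{and}\quad\{w\ne0,\ y=0,\ A(wU')=0\}.
\]
Since $\dim U'>\dim U$, the set $\Sigma'$ contains all the $R_r$. Also $\Sigma'\cap\Sigma''=R_{\le k-1}$. The dimensions of
$\Sigma'$ and $\Sigma''$ are $7$ and $5$ in case (I), and $33$ and $9$ in case (II). By transversality, $dF\neq0$ on $V^h$ outside
$\pi^{-1}(\Sigma'\cup\Sigma'')$, which has codimension at least $4$ in $X$. Hence $V^h$ is reduced and normal.

By \eqref{model}, along each of the two outer strata above, $V(P)$ is locally the product of a manifold with a nondegenerate quadric cone
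in some $\C^{2l}$, $l\ge2$. The link of this cone has the homology of $S^{2l-2}\times S^{2l-1}$. So \eqref{sigma} gives
\[
\sigma(V^h)=\pi^{-1}\Sigma'\cup\pi^{-1}\Sigma''.
\]
The two sets on the right have different pure dimensions. The first is the locus of larger local dimension, and the second is the
closure of the rest. Hence both are determined topologically, and so is their intersection $\pi^{-1}R_{\le k-1}$.

Let $O$ be a small conic neighborhood in $R_{\le k-1}$ of a point of $R_{k-2}$. Its preimage in $\widetilde R$ is a complex manifold homotopy
equivalent to $\proj^1$. The set $O\setminus R_{k-2}$ is obtained from this manifold by removing an analytic subset of codimension at least $2$.
Hence $H^2(O\setminus R_{k-2};\Z)\ne0$. If the product of $O$ with a ball were a topological manifold, duality would give
$H^2(O\setminus R_{k-2};\Z)=H^2(O;\Z)=0$, because $R_{k-2}$ has real codimension at least $4$ in $O$. Therefore
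\[
\sigma(\pi^{-1}R_{\le k-1})=\pi^{-1}R_{\le k-2}.
\]

This set is $S$ in case (I) and $Y$ in case (II). In case (II), $R_{\le1}$ is the cone over a lens space that is not a homology sphere,
so $\sigma(Y)=S$.
\end{proof}

\begin{thm}\label{singularstratum}
Let $h$ satisfy \eqref{H}. The embedded topological type of $V^h$ is the same at all points of $S$, and
$(X,V^h)\cong S\times(W,V(P))$. At no point outside $S$ is the germ of $V^h$ homeomorphic to $(V^h,0)$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{trivial} and the second from Proposition \ref{recognition}.
\end{proof}

Case (I) is the theorem stated in the introduction for the polynomial \eqref{explicit}.


\section{Subanalytic types}

In this section we are in case (II). By Proposition \ref{equivalence}, $Y\setminus S=R_1^h$ has fundamental group $\Z/5$.
The group $\pi_1(R_1)$ is generated by the loop $u\mapsto uA$, $|u|=1$. For a primitive fifth root of unity $\zeta$, let $\rho_\zeta$ be the
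pullback to $Y\setminus S$ of the unitary local system of rank one on $R_1$ with holonomy $\zeta$ along this loop.

Let $\ell^h$ be the link of $Y\setminus S$ at the origin. We use the torsion $\tau$ described in Appendix \ref{torsion}.
We allow $h=z_1$, for which $\Delta=1$ and $V^h\cong\C^{m-1}\times V(P)$.

\subsection{Computation of the torsion}

\begin{prop}\label{computation}
The pair $(\ell^h,\rho_\zeta)$ is acyclic, and
\[
\tau(\ell^h,\rho_\zeta)=|\zeta-1|^{3}\,|\Delta(\zeta)|^{13\,(-1)^{m-1}} .
\]
\end{prop}

\begin{proof}
The action of $\R_{>0}$ identifies $\ell^h$ semialgebraically with
\[
\{(z,A);\ A\in R_1,\ |A|=1,\ h(z)=t(A)\}.
\]
Project this set to $\proj^2$ by $\ev_v\mapsto[v]$. Let $Q\subset\proj^2$ be the Fermat quintic. It has genus $6$, so
$\chi_c(Q)=-10$ and $\chi_c(\proj^2\setminus Q)=13$.

Triangulate the pair $(\proj^2,Q)$. Over an open simplex $e$ choose a continuous semialgebraic section $A_e$ of norm one,
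with $t(A_e)>0$ if $e\not\subset Q$. Write $A=uA_e$ with $|u|=1$, and rescale $z$. The part of $\ell^h$ over $e$ becomes $e\times E_0$ if $e\subset Q$, and
$e\times E_1$ otherwise, where
\[
E_0=V(h)\times S^1,\qquad E_1=\{(z,u);\ |u|=1,\ h(z)=u\}.
\]
In both cases the local system is pulled back from the circle with coordinate $u$.

Since $\chi_c(V(h))=1$, properties (T2) and (T3) show that the part over $Q$ is acyclic, with torsion $|\zeta-1|^{-10}$.

The space $E_1$ is the mapping torus of the geometric monodromy $g:G\to G$, which satisfies $g^d=1$. For $j\mid d$, let $G_j$
be the set of points whose orbit has $j$ elements. Triangulate $G/\langle g\rangle$ compatibly with the images of the $G_j$. Over an
open simplex in the image of $G_j$, the mapping torus is the product of the simplex with a circle of holonomy $\zeta^j$. We have $\zeta^j\ne1$
because $5\nmid d$. Hence the part over $\proj^2\setminus Q$ is acyclic, with torsion
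\[
\Bigl(\prod_{j\mid d}|\zeta^j-1|^{\chi_c(G_j)/j}\Bigr)^{13}.
\]
The formula for the zeta function of a periodic map \cite[\S9]{milnor68} gives
\[
\prod_{j\mid d}(x^j-1)^{\chi_c(G_j)/j}=(x-1)\,\Delta(x)^{(-1)^{m-1}} .
\]
Multiplying the two contributions proves the proposition.
\end{proof}

\begin{cor}\label{invariant}
Let $h$ and $h'$ satisfy \eqref{H} with the same $m$. If $(V^h,0)$ and $(V^{h'},0)$ are subanalytically homeomorphic, then the number
\[
\theta(h)=\max_{\zeta}\ |\zeta-1|^{3}\,|\Delta(\zeta)|^{13\,(-1)^{m-1}},
\]
where $\zeta$ runs over the primitive fifth roots of unity, is the same for $h$ and $h'$.
\end{cor}

\begin{proof}
By Proposition \ref{recognition}, the homeomorphism maps the germ of $Y\setminus S$ onto the corresponding germ for $h'$.
The $\rho_\zeta$ are exactly the non-trivial unitary local systems of rank one on these germs, so the homeomorphism permutes them.
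Now apply Lemma \ref{link} and Proposition \ref{computation}.
\end{proof}

\subsection{The examples}
Let $q(x)=x^2-x+1$, and let $\varphi=(1+\sqrt5)/2$. Then $|q(\zeta)|=\varphi^{-2}$ for $\zeta=e^{\pm2\pi i/5}$, and
$|q(\zeta)|=\varphi^{2}$ for $\zeta=e^{\pm4\pi i/5}$. Suppose that $m$ is even and that $\Delta(\zeta)=q(\zeta)^n$ for all $\zeta$, with $n\ge1$. Then
\begin{equation}\label{value}
\theta(h)=|e^{2\pi i/5}-1|^3\,\varphi^{26n}>8>\theta(z_1).
\end{equation}

\begin{thm}\label{family}
Let $h=z_1^2+z_2^3$, so that $X=\C^2\times\ker t\cong\C^{40}$. Let $\gamma(s)=(s^3,-s^2,0)\in S$, and put
\[
V_s=\{x\in X;\ F(x+\gamma(s))=0\},\qquad s\in\C .
\]
The family $(V_s,0)$ is topologically trivial. For $s\ne0$ there is no subanalytic homeomorphism between $(V_0,0)$ and $(V_s,0)$.
\end{thm}

\begin{proof}
Here $d=6$ and $\Delta=q$, so \eqref{H} holds. Let $H$ be given by Theorem \ref{trivial}. Since
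$H(\gamma(s))\in\R^2\times\{0\}$, the homeomorphisms
\[
\Phi_s(x)=H^{-1}\bigl(H(x)+H(\gamma(s))\bigr)-\gamma(s)
\]
map $V_0$ onto $V_s$. They fix the origin, they and their inverses are continuous in $(x,s)$, and $\Phi_0=\mathrm{id}$.

For $s\ne0$, the map $\pi$ is a submersion at $\gamma(s)$. Hence $(V_s,0)$ is analytically isomorphic to
$(\C\times V(P),0)\cong(V^{z_1},0)$. Since $V_0=V^h$, the claim follows from Corollary \ref{invariant} and \eqref{value}.
\end{proof}

\begin{thm}\label{infinite}
For $e=31,61,91,\dots$ let
\[
h_e=z_1^2+z_2^3+z_3^e+z_4^e .
\]
The germs $(V^{h_e},0)\subset(\C^{42},0)$ all have the same embedded topological type. No two of them are subanalytically homeomorphic.
\end{thm}

\begin{proof}
The degree $d=6e$ is prime to $5$. The characteristic polynomial of $z_3^e+z_4^e$ is $(x-1)(x^e-1)^{e-2}$. The eigenvalues for
$h_e$ are the products of its roots with the two roots of $q$, see \cite[Theorem 9.1]{milnor68}. Since $e\equiv1\bmod6$, we get
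\[
\Delta(x)=q(x)\,q(x^e)^{e-2}.
\]
Thus $\Delta(1)=1$. By Theorem \ref{trivial}, each germ is ambient homeomorphic to the germ of $\R^6\times V(P)$.

Since $e\equiv1\bmod5$, we have $\Delta(\zeta)=q(\zeta)^{e-1}$. By \eqref{value} the numbers $\theta(h_e)$ are distinct, and Corollary \ref{invariant} applies.
\end{proof}

Parusi\'nski and P\u aunescu \cite[Theorem 3.3]{PP} proved that a Zariski equisingular family of hypersurface germs is locally
trivialized by a subanalytic homeomorphism. This gives the following consequence of Theorem \ref{family}.

\begin{cor}
The germs $(V_0,0)$ and $(V_1,0)$ belong to one topologically trivial family, but they cannot be joined by any finite chain of
Zariski equisingular families. \qed
\end{cor}

\begin{rem}
Appendix \ref{torsion} uses only triangulation, monotonicity and Hardt triviality. Hence Theorems \ref{family} and \ref{infinite} remain true with
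``subanalytic'' replaced by ``definable in an o-minimal expansion of the real field''.
\end{rem}


\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Stratified $h$-cobordisms.}

The following statement is a consequence of the stratified $s$-cobordism theorem of \cite{BQ}. We derive it from the
classical theorem.

\begin{prop}\label{cobordism}
Let $C$ be a compact smooth manifold with boundary $\partial_0C\sqcup\partial_1C$, with a Whitney stratification that is a product near the boundary.
Suppose that for every stratum $N$:
\begin{enumerate}
\item both inclusions $N\cap\partial_iC\to N$ are homotopy equivalences;
\item either $\dim N\ge5$, or $N$ is a compact union of arcs.
\end{enumerate}
Then there is a stratified homeomorphism $\partial_0C\times[0,1]\times\R\to C\times\R$ that is the identity on
$\partial_0C\times\{0\}\times\R$ and commutes with integer translations of $\R$.
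\end{prop}

\begin{proof}
Choose control data for $C$ that are products near the boundary, see \cite{mather,verona}. They consist of tubular retractions $p_N$ and distance functions $\delta_N$.
For strata $N'<N$ they satisfy $p_{N'}p_N=p_{N'}$ and $\delta_{N'}p_N=\delta_{N'}$, and $(p_{N'},\delta_{N'})$ is a submersion on $N$.
We normalize them so that closed tubes of radius $2$ are defined, and meet only for comparable strata. The core
\[
N^c=N\setminus\bigcup_{N'<N}\{\delta_{N'}<1\}
\]
is a compact manifold with corners. The inclusions $N^c\to N$ and $N^c\cap\partial_iC\to N\cap\partial_iC$ are homotopy equivalences.
We call the union of the faces $\{\delta_{N'}=1\}$ the \emph{side} of $N^c$. We multiply all these data by $S^1$.

We construct a function $f:C\times S^1\to[0,1]$ with $f^{-1}(i)=\partial_iC\times S^1$. It will be a submersion on each stratum, and will satisfy
$f\circ p_N=f$ on tubes of some radius greater than $1$. We proceed by induction on the strata. On a union of arcs we take a parameter along each arc.

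Let $\dim N\ge5$, and suppose that $f$ is defined on all smaller strata. The formulas $f=f\circ p_{N'}$ are compatible. They define $f$ on the
complement of $N^c\times S^1$ in $N\times S^1$, and on a neighborhood of the side. For a chain $N_1<\dots<N_j<N$, the control conditions imply that
$(p_{N_1},\delta_{N_1},\dots,\delta_{N_j})$ is a submersion on $N$. Hence so is $(f,\delta_{N_1},\dots,\delta_{N_j})$. Near the side there is therefore
a vector field that is tangent to all its faces and lifts the unit vector field of $[0,1]$. It gives a product structure on a neighborhood of the side,
for which $f$ is the projection.

After rounding the corners of the side, $N^c\times S^1$ is an $h$-cobordism of dimension at least $6$ with a product structure along its side.
Its Whitehead torsion vanishes by the product formula \cite{KS}, because $\chi(S^1)=0$. By the relative $s$-cobordism theorem
\cite{kervaire,milnor66}, the product structure extends to all of $N^c\times S^1$. This extends $f$, after a slight shrinking of the tubes.

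The resulting $f$ is a proper controlled submersion. Thom's first isotopy lemma \cite{mather} gives a stratified homeomorphism
$\partial_0C\times[0,1]\times S^1\to C\times S^1$ that is the identity at level $0$. Level $0$ is a deformation retract of the source.
Hence this homeomorphism lifts equivariantly to the coverings induced by $\R\to S^1$.
\end{proof}


\section{Torsion of subanalytic sets.}\label{torsion}

We recall Reidemeister torsion in the form used by Milnor \cite{milnor61}, adapted to subanalytic sets. In this appendix sets are
locally closed, and sets and maps are globally subanalytic. For triangulation and Hardt triviality see \cite[Chapters 8 and 9]{vdD}.

A \emph{cell partition} of $E$ is a finite partition into subanalytic open cells that, together with the point at infinity, form a CW structure on the
one-point compactification of $E$. Triangulating a compactification of $E$ gives such a partition, compatible with any finite family of subsets.
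In particular, any two cell partitions have a common refinement.

Let $\rho$ be a unitary local system of rank one on $E$. The cellular cochain complex of a cell partition computes $H^*_c(E;\rho)$. It has a basis
consisting of a flat section of norm one over each oriented cell. We call $(E,\rho)$ \emph{acyclic} if $H_c^*(E;\rho)=0$. In that case
$\tau(E,\rho)>0$ denotes the absolute value of the torsion of this based complex. We use the convention in which a circle with holonomy
$u\ne1$ has torsion $|u-1|$. The following properties hold.
\begin{enumerate}
\item[(T1)] $\tau(E,\rho)$ does not depend on the cell partition. Hence it is invariant under subanalytic homeomorphisms.
\item[(T2)] Let $E'\subset E$ be closed. If two of $E$, $E'$, $E\setminus E'$ are acyclic, then so is the third, and
$\tau(E)=\tau(E')\,\tau(E\setminus E')$.
\item[(T3)] If $\rho$ is pulled back from $S^1$ and has holonomy $u\neq1$, then $E\times S^1$ is acyclic, with torsion $|u-1|^{\chi_c(E)}$.
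\item[(T4)] For every $\rho$, the set $E\times(0,1]$ is acyclic, with torsion $1$.
\end{enumerate}
Property (T1) is invariance under subdivision \cite[\S7]{milnor66}. Property (T2) is multiplicativity in exact sequences \cite[\S3]{milnor66}.
By (T2), the last two properties reduce to the case where $E$ is a cell, and there the complex has only two generators.

\begin{lem}\label{link}
Let $E$ be bounded and let $o\in\overline E\setminus E$. Let $r_1,r_2:\overline E\to[0,\infty)$ be continuous subanalytic functions that vanish only at $o$.
Suppose that the links $\ell_i=E\cap\{r_i=\varepsilon_i\}$ are acyclic for $\rho$ for all small $\varepsilon_i>0$. Then
$\tau(\ell_1,\rho)=\tau(\ell_2,\rho)$ for all small $\varepsilon_1,\varepsilon_2$.
\end{lem}

\begin{proof}
By Hardt triviality for $r_i$, the number $\tau(\ell_i,\rho)$ does not depend on small $\varepsilon_i$. So we may take $\varepsilon_2\ll\varepsilon_1$.

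Apply Hardt triviality to $r=(r_1,r_2):E\to\R^2$. The compact set $r(\overline E)$ meets the axes only at the origin. Hence, near the origin,
$r(E)$ is a finite union of graphs of increasing functions starting at $0$ and of open sectors between such graphs, and $r$ is trivial over each of them.

Put $\Omega=E\cap\{r_1<\varepsilon_1,\ r_2>\varepsilon_2\}$. Then
\[
\Omega\cup\ell_1=E\cap\{r_1\le\varepsilon_1,\ r_2>\varepsilon_2\},\qquad
\Omega\cup\ell_2=E\cap\{r_1<\varepsilon_1,\ r_2\ge\varepsilon_2\}.
\]
The part of either set over a graph or over a sector is a product with a half-open interval. By (T4) and (T2), both sets are acyclic with torsion $1$.
Since $\ell_i$ is closed in $\Omega\cup\ell_i$, property (T2) shows that $\Omega$ is acyclic and that
\[
\tau(\ell_1,\rho)=\tau(\Omega,\rho)^{-1}=\tau(\ell_2,\rho).\qedhere
\]
\end{proof}


\end{document}
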